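\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\R}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Ex}{\mathbb E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bN}{\mathbf N}
\newcommand{\bB}{\mathbf B}
\newcommand{\bC}{\mathbf C}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\EL}{EL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[A unique embedding into the ultrapower]{A nonamenable II$_1$ factor with a unique embedding into its ultrapower}
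\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The universal theory of a II$_1$ factor records which algebras embed into its ultrapower. We construct a nonamenable separable II$_1$ factor $M$ and classify the embeddings of $M$ into all amplifications of $M^\cU$. Every embedding into $M^\cU$ is unitarily conjugate to the diagonal one, and neither $M_2(M)$ nor $M^{\mathrm{op}}$ embeds into $M^\cU$. We also obtain continuum many pairwise incomparable universal theories of II$_1$ factors.
\end{abstract}

\maketitle

\section{Introduction}

Fix a nonprincipal ultrafilter $\cU$ on $\N$ and write $\R$ for the hyperfinite II$_1$ factor. The Connes Embedding Problem (CEP) \cite{Co} amounts to asking whether all II$_1$ factors have the same universal theory \cite{FHS}. Goldbring and Hart \cite{GH} showed that a negative answer would produce continuum many universal theories of type II$_1$ algebras; their examples are weighted direct sums and so are not factors. The answer is indeed negative \cite{MIP}, and infinitely many universal theories of factors were then found in \cite{GH2}. This leaves the question of what the universal theory of a factor $M$ can say about $M$, or equivalently, of how restricted the embeddings into $M^\cU$ can be.

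Two test questions appear as Problems 33 and 42 in Kunnawalkam Elayavalli's list \cite{KE}. The first asks for a nonamenable separable II$_1$ factor $M$ with the \emph{Jung property}, meaning that any two embeddings $M\to M^\cU$ are unitarily conjugate. Among Connes embeddable factors only $\R$ has this property \cite{Ju,AK}. If conjugation by arbitrary automorphisms of $M^\cU$ is allowed, then there is a nonamenable example under the continuum hypothesis \cite{AGK}. The second question asks whether $M_2(M)$ always embeds into $M^\cU$, as it does when $M$ is Connes embeddable or McDuff.

In this paper, we answer both questions. We construct nonamenable separable II$_1$ factors $M_\lambda=\mathcal A_\lambda\rtimes G$, for $0<\lambda<1/9$, where $G$ is a fixed perfect group. We prove in Theorem \ref{main} that an embedding $M_\mu\to(M_\lambda^t)^\cU$ exists only if $\mu=\lambda$ and $t$ is an integer, and that it is then unitarily conjugate to
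$$au_g\mapsto au_g\otimes\sigma(g)$$
for a representation $\sigma:G\to U(t)$. Moreover, $M_\mu^{\mathrm{op}}$ embeds into no $(M_\lambda^t)^\cU$. The cases $t=1$ and $t=1/2$ settle the two questions.

The closest earlier results are of two kinds. Popa and Vaes \cite{PV} and Chifan, Ioana, Osin and Sun \cite{CIOS} classified the embeddings within certain families of separable factors, with no ultrapower in the target. On the model-theoretic side, Peterson \cite{Pe} used deformation/rigidity to distinguish complete theories, and Ando and Goldbring \cite{AG} proved that matrix ultraproducts have trivial first-order fundamental group; see also \cite{AT}. The latter results need alternating quantifiers, since every matrix ultraproduct has the universal theory of $\R$.

The proof has two parts. We first show that approximate representations of certain Steinberg groups, in any finite factor, are close to exact ones. We then attach finite-dimensional algebras to subgroups of $G$ in such a way that only the obvious exact representations extend to the crossed product. The first part borrows the idea of self-improvement from the quantum low degree test \cite{LDT}. In the second, the use of centralizers of Kazhdan subgroups to obstruct matrix approximation is inspired by the construction of nonhyperlinear groups in \cite{Th,ALT}, and the use of two-point spaces with unequal weights to remove symmetries is familiar from \cite{PV}. Our factors are necessarily counterexamples to CEP, but no earlier refutation of CEP is used.

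Consequences for universal theories are collected in the last section.

\section{Prerequisites from Logic, Groups and Operator Algebras}

Embeddings of tracial von Neumann algebras are unital and trace preserving. As in \cite{GH}, $\Th_\forall(B)$ is the function giving the value in $B$ of each universal sentence. We need one fact from logic.

\begin{fact}[\cite{FHS}]\label{logic}
For separable $A$, we have $\Th_\forall(A)\leq\Th_\forall(B)$ if and only if $A$ embeds into $B^\cU$.
\end{fact}

For a tracial von Neumann algebra $B$, set $B_\infty:=B\,\overline\otimes\,\mathcal B(\ell^2)$, with its semifinite trace $\Tr$ and the associated norm $\|\cdot\|_2$. A \emph{representation} of a group in $B_\infty$ is a homomorphism $\pi$ into $U(pB_\infty p)$, where $p=\pi(1)$ is a projection of finite trace. It is the direct sum of an \emph{atomic} and a \emph{diffuse} part, according to the von Neumann algebra it generates. An \emph{intertwiner} from $\pi'$ to $\pi$ is an element $x=\pi(1)x\pi'(1)$ with $\pi(g)x=x\pi'(g)$ for all $g$. The representations are \emph{equivalent} if some intertwiner is a partial isometry from $\pi'(1)$ onto $\pi(1)$.

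Given projections $e,f$ of finite trace, call $x=fxe$ a \emph{$\delta$-unitary from $e$ to $f$} if $\|x^*x-e\|_2\leq\delta$ and $\|xx^*-f\|_2\leq\delta$. By polar decomposition, $x$ is then within $2\delta$ of a partial isometry with initial projection $e$. If $e=f$, we can take this partial isometry to be a unitary of $eB_\infty e$. With this remark, the theorem of Gowers and Hatami, as extended by De Chiffre, Ozawa and Thom, takes the following form.

\begin{fact}[\cite{GoH,DOT}]\label{finite}
There is an absolute constant $C$ such that the following holds. Let $B$ be a finite factor, $p\in B_\infty$ a projection of finite trace, and $\Lambda$ a finite group. If $f:\Lambda\to U(pB_\infty p)$ satisfies $\|f(gh)-f(g)f(h)\|_2\leq\epsilon$ for all $g,h$, then there is a representation $\pi$ of $\Lambda$ in $B_\infty$ with $\|\pi(g)-f(g)\|_2\leq C\epsilon$ for all $g$.
\end{fact}

\subsection{Groups}
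For a unital ring $R$, the group $\EL_n(R)$ is generated by the elementary matrices $e_{ij}(r)$. It is a quotient of the Steinberg group $\St_n(R)$, which has generators $x_{ij}(r)$, for $i\neq j$ and $r\in R$, and relations
\begin{gather*}
x_{ij}(r)x_{ij}(s)=x_{ij}(r+s),\qquad [x_{ij}(r),x_{jl}(s)]=x_{il}(rs)\quad(i\neq l),\\
[x_{ij}(r),x_{lm}(s)]=1\quad(j\neq l,\ i\neq m).
\end{gather*}
Our convention in groups is $[a,b]=aba^{-1}b^{-1}$.

\begin{fact}[\cite{EJ}]\label{T}
If $R$ is finitely generated and $n\geq3$, then $\St_n(R)$ has property (T).
\end{fact}

A unitary representation of $\SL_d(\Z)$ is a \emph{congruence} representation if it is a direct sum of representations, each factoring through some $\SL_d(\Z/m\Z)$.

\begin{fact}[\cite{Be}]\label{bekka}
The atomic part of a representation of $\SL_3(\Z)$ in $B_\infty$ is a congruence representation. The diffuse part, if nonzero, extends to a normal isomorphism from the factor $L(\SL_3(\Z))$ onto the algebra it generates.
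\end{fact}

\begin{fact}[\cite{No,BV}]\label{expand}
Let $F\leq\SL_2(\Z)$ be Zariski dense and generated by a finite set $S$, and let $\overline F$ be its closure in $\SL_2(\Z)$ for the congruence topology. Then $\overline F$ has finite index in $\SL_2(\Z)$, and the Cayley graphs of the reductions of $F$ modulo all integers form an expander family. Thus there is $\kappa$ such that, in any congruence representation, each vector $\xi$ is within $\kappa\max_{s\in S}\|s\xi-\xi\|$ of an $\overline F$-invariant vector.
\end{fact}

We also recall from \cite{CCJJV} that the countable groups with the Haagerup property include the amenable groups and are closed under subgroups, finite index overgroups and countable free products. Their group von Neumann algebras have the Haagerup property.

\subsection{Intertwining}
Let $B$ be separable, let $D\subseteq B$ be a von Neumann subalgebra, and let $\pi$ be a representation of a countable group in $B_\infty$. Write $\pi\prec_BD$ if there is a nonzero intertwiner in $B_\infty$ between $\pi$ and a representation in $D_\infty$. Equivalently, the right $B$-module $\pi(1)(L^2(B)\otimes\ell^2)$ has a nonzero $\pi$-invariant $D$-submodule of finite $D$-dimension.

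\begin{fact}[\cite{Po,IPP}]\label{popa}
If $\pi\not\prec_BD_j$ for $j=1,2,\ldots$, then there are group elements $g_\nu$ with $\|E_{D_j}(x\pi(g_\nu)y)\|_2\to0$ for all $j$ and all $x,y\in B$.
\end{fact}

\begin{fact}\label{kazhdan}
Let $\pi$ be a nonzero representation of a group with property (T) in $B_\infty$.
\begin{enumerate}
\item (\cite{IPP}; see also \cite{Io}) If $B=B_1*_DB_2$, then $\pi\prec_BB_1$ or $\pi\prec_BB_2$.
\item (\cite{CJ,Po2}) If $B$ has the Haagerup property, then $\pi$ is atomic.
\end{enumerate}
\end{fact}

\section{Self-improvement implies Stability}

\emph{In this section, $q$ is a prime, $k=\mathbb F_q$, $n\geq11$, and $B$ is a finite factor.} The notation $\lesssim$ hides an absolute constant, and $x\approx_\delta y$ means $\|x-y\|_2\lesssim\delta$.

Set $K:=\SL_n(k)$ and let $L$ be a $k$-vector space with finite basis $X$. A \emph{pair} is $a=(U,\Phi)$, where $U\leq k^n$ and $\Phi\leq(k^n)^*$ are nonzero subspaces with $\Phi(U)=0$. Its \emph{size} is $(\dim U,\dim\Phi)$, and it is \emph{small} if both dimensions are at most $2$. We order pairs by inclusion in both coordinates and say that $b$ \emph{covers} $a$ if $b\geq a$ and the total dimension increases by one. A chain of pairs is a partial flag in $k^n$, so $K$ is transitive on chains with given sizes. Set $V_a:=U\otimes\Phi\otimes L$, and let $\mathcal S$ be the union of the $V_a$ for small $a$.

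An \emph{$\epsilon$-model} consists of a representation $\rho$ of $K$ in $B_\infty$, with unit $p$, and a map $y:\mathcal S\to U(pB_\infty p)$ such that
$$\|\rho(g)y(v)\rho(g)^*-y(gv)\|_2\leq\epsilon,\qquad\|y(v)y(v')-y(v+v')\|_2\leq\epsilon$$
whenever $g\in K$ and $v,v'\in V_a$ for a small pair $a$. The distance between two models is the largest $\|\cdot\|_2$-distance between corresponding values.

We begin with a variant of Connes' joint distribution trick \cite{Co}.

\begin{lemma}\label{threshold}
If $D,D'$ are positive contractions supported on a projection of finite trace, then
$$\int_{1/3}^{2/3}\|1_{>s}(D)-1_{>s}(D')\|_2^2\,ds\leq3\|D-D'\|_2\Tr(D-D^2)^{1/2}+6\|D-D'\|_2^2.$$
\end{lemma}

\begin{proof}
Work under that projection, and let $\nu$ be the measure on $[0,1]^2$ with $\nu(S\times S')=\Tr(1_S(D)1_{S'}(D'))$. Then $\int|x-y|^2d\nu=\|D-D'\|_2^2$. The left side is the $\nu$-integral of the length of the part of $[\frac13,\frac23]$ lying between $x$ and $y$. This length is at most $|x-y|1_{[1/6,5/6]}(x)+6|x-y|^2$. Now use Cauchy--Schwarz and $1_{[1/6,5/6]}(x)\leq9(x-x^2)$.
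\end{proof}

\begin{prop}\label{improve}
For an absolute constant $C$, every $\epsilon$-model is within $C\epsilon$ of a $Cq^{-1/4}\epsilon$-model.
\end{prop}

\begin{proof}
Let $(\rho,y)$ be an $\epsilon$-model with unit $p$, and set $\eta:=q^{-1/4}\epsilon$.

\emph{Step 1: averaging.} Fix a pair $c_0$ of size $(5,5)$, with bases $(u_i)$ and $(\varphi_j)$. For $v=\sum u_i\otimes\varphi_j\otimes r_{ij}\in V_{c_0}$, set $f(v):=\prod y(u_i\otimes\varphi_j\otimes r_{ij})$, in a fixed order. Any two elementary tensors in $V_{c_0}$ lie in a common $V_a$ with $a$ small. Hence boundedly many uses of the relations give $f(v)f(v')\approx_\epsilon f(v+v')$, and also $f(v)\approx_\epsilon y(v)$ when $v$ is an elementary tensor. Apply Fact \ref{finite} and extend by the identity to get a homomorphism $\pi:V_{c_0}\to U(B_\infty)$ with $\pi(v)p\approx_\epsilon f(v)$.

For a pair $a$ of size at most $(4,4)$ and $v\in V_a$, define
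$$\Psi_a(v):=\Ex_g\,\Theta_g(v),\qquad\Theta_g(v):=\rho(g)\pi(g^{-1}v)\rho(g)^*,$$
where $g$ is uniform among the elements of $K$ with $a\leq gc_0$. Write $v$ as a sum of at most $16$ elementary tensors $v_j\in V_a$. Then $\Theta_g(v)\approx_\epsilon\prod y(v_j)$ for every such $g$. So $\Theta_g(v)$ has variance $\lesssim\epsilon^2$, and $\Psi_a(v)\approx_\epsilon y(v)$ if $a$ is small. Moreover,
$$\|p\|_2^2-\|\Theta_g(v)\|_2^2=\|(1-p)\pi(g^{-1}v)p\|_2^2\lesssim\epsilon^2.$$
The function $\Psi_a$ is positive definite, so $\Psi_a(v)=\sum_{\chi\in\widehat V_a}\chi(v)E_a(\chi)$ with $E_a(\chi)\geq0$ and $\sum_\chi E_a(\chi)=p$. Parseval's identity and the preceding estimates give
\begin{equation}\label{sharp}
\sum_{\chi\neq\chi'}\Tr(E_a(\chi)E_a(\chi'))=\sum_\chi\Tr(E_a(\chi)-E_a(\chi)^2)\lesssim\epsilon^2.
\end{equation}
The construction is exactly equivariant: $E_{ga}(g\chi)=\rho(g)E_a(\chi)\rho(g)^*$.

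\emph{Step 2: the gain.} Let $D_a$ be the diagonal matrix with entries $E_a(\chi)$. Suppose that $b$ covers $a$ and has size at most $(4,4)$. Let $T$ be the $\widehat V_a\times\widehat V_b$ matrix whose only nonzero entry in column $\chi$ is $E_b(\chi)^{1/2}$, in row $\chi|_a:=\chi|_{V_a}$. It is a contraction, and we claim that
\begin{equation}\label{gain}
\|TT^*-D_a\|_2^2\lesssim\epsilon^2/q,\qquad\|T^*T-D_b\|_2^2\lesssim\epsilon^2/q.
\end{equation}
Both norms depend only on the sizes of $a$ and $b$, so we may average over either pair. By symmetry, suppose that $b$ enlarges the first coordinate of $a=(U,\Phi)$.

The first quantity is $\Ex_{v\in V_a}\|\Psi_b(v)-\Psi_a(v)\|_2^2$. Fix $a$ and $v$. The possible $b$ are the lines in $\Phi^\perp/U$, and $h(b):=\Psi_b(v)-\Psi_a(v)$ has mean zero. For random $g$ with $a\leq gc_0$, those $b$ below $gc_0$ are the lines in a uniformly random subspace of dimension $5-\dim U\geq2$. Let $\bar h(g)$ be the average of $h$ over these lines. The values of $h$ at two random distinct lines are nonpositively correlated, so $\Ex\|\bar h\|_2^2\leq q^{-1}\Ex\|h\|_2^2$. Therefore
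$$\Ex_b\|h(b)\|_2^2=\Ex_g\langle\Theta_g(v)-\Psi_a(v),\bar h(g)\rangle\lesssim\epsilon q^{-1/2}\big(\Ex_b\|h(b)\|_2^2\big)^{1/2},$$
which gives the first estimate.

The second quantity is the sum of $\Tr(E_b(\chi)E_b(\chi'))$ over $\chi\neq\chi'$ with $\chi|_a=\chi'|_a$. For fixed $b$ there are more than $q$ choices of $a$, and any two of the corresponding $V_a$ span $V_b$. So distinct characters agree on at most one of them, and the second estimate follows from \eqref{sharp}.

\emph{Step 3: rounding.} There are boundedly many $K$-orbits of coverings. By Lemma \ref{threshold}, \eqref{sharp} and \eqref{gain}, there is one $s\in[\frac13,\frac23]$ such that, for all of them,
$$1_{>s}(TT^*)\approx_\eta e_a,\qquad 1_{>s}(T^*T)\approx_\eta e_b,\qquad\text{where }e_a:=1_{>s}(D_a).$$
Let $e_a(\chi)$ be the diagonal entries of $e_a$; their sum is at most $3p$. Let $J_a$ be the row $(e_a(\chi))_\chi$. For $a\leq b$, let $U_{ab}$ be the matrix whose only nonzero entry in column $\chi$ is $e_a(\chi|_a)e_b(\chi)$, in row $\chi|_a$. These matrices have operator norm at most $\sqrt3$.

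The function $\phi(x):=x^{-1/2}1_{>s}(x)$ is $s^{-1/2}1_{>s}$ plus a $3$-Lipschitz function. So for a covering, $T\phi(D_b)\approx_\eta T\phi(T^*T)$. The right side is a partial isometry from $1_{>s}(T^*T)$ to $1_{>s}(TT^*)$, and the left side has entries $e_b(\chi)$. It follows that $U_{ab}=e_aT\phi(D_b)$ is an $O(\eta)$-unitary from $e_b$ to $e_a$, and that
$$\sum_{\chi\in\widehat V_b}\|(1-e_a(\chi|_a))e_b(\chi)\|_2^2\lesssim\eta^2.$$
Comparing columns, we deduce $J_aU_{ab}\approx_\eta J_b$ and $U_{a'a}U_{ab}\approx_\eta U_{a'b}$ for $a'\leq a$. Now compose along chains of coverings. For all $a\leq b\leq c$ of size at most $(4,4)$, the matrix $U_{ab}$ is an $O(\eta)$-unitary and
\begin{equation}\label{flat}
U_{ab}U_{bc}\approx_\eta U_{ac},\qquad J_aU_{ab}\approx_\eta J_b.
\end{equation}

The group $V_a$ acts on $e_a$ by $Y_a(v):=\diag(\chi(v)e_a(\chi))$, and $U_{ab}Y_b(v)=Y_a(v)U_{ab}$ for $v\in V_a$. Each $g\in K$ gives a unitary $\hat\rho(g)$ from $e_a$ to $e_{ga}$, by applying $\rho(g)$ and permuting characters. These unitaries compose exactly and carry $U_{ab}$ to $U_{ga,gb}$ and $Y_a(v)$ to $Y_{ga}(gv)$. They also satisfy $J_{ga}\hat\rho(g)=\rho(g)J_a$.

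Since $|\sqrt x-1_{>s}(x)|^2\lesssim x-x^2$, \eqref{sharp} shows that $J_a\approx_\epsilon(E_a(\chi)^{1/2})_\chi$. Using \eqref{sharp} again, $J_a$ is an $O(\epsilon)$-unitary from $e_a$ to $p$, and $J_aY_a(v)J_a^*\approx_\epsilon\Psi_a(v)$.

\emph{Step 4: gluing.} Call two pairs \emph{compatible} if their coordinatewise sum $a\vee b$ is a pair. If this sum has size at most $(4,4)$, set $W_{ab}:=U_{a,a\vee b}U_{b,a\vee b}^*$. By \eqref{flat}, $W_{ab}W_{bc}\approx_\eta W_{ac}$ whenever $a\vee b\vee c$ is a pair of size at most $(4,4)$. Since $n\geq8$, for any family of pairs whose sizes add up to at most $(6,6)$, some pair of size $(1,1)$ is compatible with each member.

For small $a,b$, choose $o$ of size $(1,1)$ compatible with both, and set $Z_{ab}:=W_{ao}W_{ob}$. If $o'$ is another choice, take $o''$ of size $(1,1)$ compatible with $a,b,o,o'$. Then
$$W_{ao}W_{ob}\approx_\eta W_{ao}W_{oo''}W_{o''b}\approx_\eta W_{ao''}W_{o''b},$$
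and likewise for $o'$. So $Z_{ab}$ is independent of $o$ up to $O(\eta)$, and hence is $K$-equivariant up to $O(\eta)$. Using a common $o$, we get
$$Z_{ab}Z_{bc}\approx_\eta Z_{ac},\qquad J_aZ_{ab}\approx_\eta J_b,\qquad Z_{ab}\approx_\eta U_{ab}\ \text{ if }a\leq b.$$
Fix a small pair $a_0$ and set
$$\rho'(g):=Z_{a_0,ga_0}\hat\rho(g),\qquad y'(v):=Z_{a_0a}Y_a(v)Z_{aa_0}\quad(v\in V_a,\ a\text{ small}).$$
For $v\neq0$ there is a least $a$ with $v\in V_a$, so $y'(v)$ is independent of $a$ up to $O(\eta)$. Thus $\rho'$ and $y'$ are $O(\eta)$-unitaries on $e_{a_0}$ satisfying, up to $O(\eta)$, the multiplication table of $K$ and the two relations of a model. By polar decomposition and Fact \ref{finite}, they are within $O(\eta)$ of an $O(\eta)$-model in a matrix algebra over $B_\infty$.

Finally, $J_{a_0}\rho'(g)J_{a_0}^*\approx_\epsilon\rho(g)$ and $J_{a_0}y'(v)J_{a_0}^*\approx_\epsilon y(v)$. Conjugate the new model into $B_\infty$ by a partial isometry that is within $O(\epsilon)$ of $J_{a_0}$ and whose initial projection is the unit of the model.
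\end{proof}

The next lemma is the usual reconstruction of a ring from commutator relations; compare \cite[\S5]{Mi}. We write $E_{ij}$ for the matrix units in $k^n\otimes(k^n)^*$.

\begin{lemma}\label{ring}
A $0$-model defines a representation of $\St_n(k\langle X\rangle)$ with $x_{ij}(1)\mapsto\rho(e_{ij}(1))$ and $x_{ij}(r)\mapsto y(E_{ij}\otimes r)$ for $r\in X$.
\end{lemma}

\begin{proof}
Consider families $x=(x_{ij})_{i\neq j}$ in $U(pB_\infty p)$, and let $\iota$ be the family $(\rho(e_{ij}(1)))$. Call a set of families containing $\iota$ \emph{coherent} if all its members $x,x'$ satisfy
\begin{enumerate}
\item[(i)] $[x_{ij},x'_{lm}]=1$ when $j\neq l$ and $i\neq m$;
\item[(ii)] $[x_{ij},\iota_{jl}]=x_{il}=[\iota_{ij},x_{jl}]$ for distinct $i,j,l$.
\end{enumerate}
By the relations of a model, the families in the statement form a coherent set. In any group,
\begin{equation}\label{HW}
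[a,[b,c]]=[[a,b],c]\quad\text{if $[a,c]=1$ and $[b,c]$ commutes with $[a,b]$ and $c$.}
\end{equation}
Applying this to $x_{ij},\iota_{jm},x'_{ml}$ shows that $(x\cdot x')_{il}:=[x_{ij},x'_{jl}]$ is independent of $j$. Adjoining $x\cdot x'$ preserves coherence: for (i), choose $j$ different from all the other indices, and then (ii) follows from \eqref{HW}. Adjoining $(x+x')_{ij}:=x_{ij}x'_{ij}$ also preserves coherence.

Close under these two operations. Multiplication is associative by \eqref{HW}, distributes over addition by (i), and has unit $\iota$, whose additive order divides $q$. We obtain a $k$-algebra whose members satisfy the Steinberg relations by definition, and $k\langle X\rangle$ maps to it.
\end{proof}

\begin{thm}\label{stable}
Given $n\geq11$ and $d$, the following holds for all sufficiently large primes $q$. Let $R$ be a finitely presented $\mathbb F_q$-algebra on $d$ generators, let $B_i$ be finite factors, and let $\theta=(\theta_i):\EL_n(R)\to U(\prod_\cU B_i)$ be a homomorphism. Then there are representations $\pi_i$ of $\St_n(R)$ in $(B_i)_\infty$ such that
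$$\lim_\cU\|\pi_i(g)-\theta_i(\bar g)\|_2=0$$
for every $g\in\St_n(R)$, where $\bar g$ is its image in $\EL_n(R)$.
\end{thm}

\begin{proof}
Let $X$ be the generating set. Each $v\in\mathcal S$ gives an element $1+v$ of $\EL_n(R)$. By Fact \ref{finite}, the values of $\theta$ on these elements and on $K$ are approximated by $\epsilon_i$-models with $\lim_\cU\epsilon_i=0$. If $Cq^{-1/4}\leq\frac12$, iterating Proposition \ref{improve} gives a Cauchy sequence of models, whose limit is a $0$-model at distance at most $2C\epsilon_i$. Lemma \ref{ring} now gives the desired representations, except that they are representations of $\Lambda:=\St_n(k\langle X\rangle)$.

The group $\St_n(R)$ is obtained from $\Lambda$ by killing $x_{12}(r)$ for finitely many $r$. Fix such an $r$ and a representation $\pi$ of $\Lambda$, and let $f_{ij}$ be the support projection of $\pi(x_{ij}(r))-1$. Since $x_{12}(r)^q=1$, we have $\Tr f_{12}\leq q^2\|\pi(x_{12}(r))-\pi(1)\|_2^2$. It suffices to show that the central support of $f_{12}$ in $\pi(\Lambda)''$ has trace at most $2\Tr f_{12}$, for we may then remove it.

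The $q+1$ lines in the plane $\{x_{ij}(ar)x_{il}(br):a,b\in k\}$ are conjugate in $\Lambda$, and each nontrivial character of the plane is trivial on exactly one line. It follows that $\|f_{ij}-f_{il}\|_2^2=2q^{-1}\Tr f_{ij}$. The same holds in columns, so $\|f_{12}-f_{ij}\|_2\lesssim q^{-1/2}\|f_{12}\|_2$ for all $i\neq j$. Now $f_{ij}$ commutes with $\pi(x_{ij}(s))$ for all $s$. Apply Fact \ref{T} to $\St_n(\Z\langle X\rangle)$, which does not depend on $q$. For large $q$ we get
$$\|f_{12}-E(f_{12})\|_2\leq\tfrac12\|f_{12}\|_2,$$
where $E$ is the expectation onto the center of $\pi(\Lambda)''$. This also applies to the summand of $\pi$ under $e:=1_{[0,1/2]}(E(f_{12}))$. There $\|f_{12}e-E(f_{12})e\|_2^2\geq\frac12\|f_{12}e\|_2^2$, so $f_{12}e=0$. Hence the central support of $f_{12}$ is at most $2E(f_{12})$.
\end{proof}

\section{The Factors}

\subsection{The group}
Let $\Gamma$ and $\Gamma'$ be two copies of $\SL_3(\Z)$, and form the double $\Gamma*_{\langle u\rangle}\Gamma'$ along $u:=e_{12}(2)$. In the upper left $\SL_2(\Z)\leq\Gamma'$, the elements $u$ and $v:=e_{21}(2)$ generate a free group. Set
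$$F^0:=\langle vuv^{-1},v^2uv^{-2}\rangle,\qquad F:=\langle u\rangle*F^0,\qquad H:=\langle\Gamma,F\rangle=\Gamma*F^0.$$
Then $H\cap\Gamma'=F$. The group $F$ is Zariski dense and has infinite index in $\SL_2(\Z)$, so $[\overline F:F]=\infty$ by Fact \ref{expand}.

Set $\ell:=819$; this number is explained below. Let $P$ be the free product of an infinite cyclic group $\langle\zeta\rangle$ and $\ell$ copies $P_1,\ldots,P_\ell$ of the double. It is finitely presented. It is also residually finite, since $\langle u\rangle$ is closed in the congruence topology of $\SL_3(\Z)$.

Fix a finite symmetric generating set $X$ of $P$ and an odd $m\geq\max(|X|,5)$, and set $n:=3m$. Choose a prime $q\equiv2\pmod n$ large enough for Theorem \ref{stable} with $d=|X|$. Set
$$k:=\mathbb F_q,\qquad R:=k[P],\qquad G:=\EL_n(R),\qquad K:=\SL_n(k),\qquad N:=L(G).$$
The group $K$ has trivial center. The group $G$ is perfect and residually finite, so $N$ is Connes embeddable. As $P_\alpha$ is perfect, $G$ contains it as a group of scalar matrices, and these commute with $K$.

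Given $g_\alpha\in G$, let $\Gamma_\alpha,\Gamma_\alpha',F^0_\alpha,F_\alpha,\overline F_\alpha$ and $H_\alpha$ be the conjugates by $g_\alpha$ of the subgroups $\Gamma,\Gamma',F^0,F,\overline F$ and $H\times K$ of $P_\alpha\times K$. We now choose the elements $g_\alpha$.

View $G$ as $\EL_3(M_m(R))$, with elementary matrices $X_{ij}(a)$. The ring $M_m(R)$ is generated by four units: $1$, $1+E_{12}$, a cyclic permutation matrix, and a diagonal matrix whose entries list $X$. So $G$ is generated by the set $\mathcal T_0$ of the $24$ elements $X_{ij}(a)$ with $a$ one of these units. Call two members of $\mathcal T_0$ \emph{neighbors} if their positions are distinct and share a row or a column. Neighbors generate a copy of $(\Z/q\Z)^2$, and the neighbor graph is connected. Let $\mathcal T$ list the members of $\mathcal T_0$ and the products $xy^{\pm1}$ for ordered pairs of neighbors. This list has $408$ entries, and $\ell=2\cdot408+3$.

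\begin{lemma}\label{choice}
We can choose $g_1,\ldots,g_\ell$, with $g_\ell=1$, such that:
\begin{enumerate}
\item for each $x\in\mathcal T$ there are $3\leq\alpha<\beta<\ell$ with $H_\alpha\cap H_\beta=\langle x\rangle$;
\item if $\alpha\geq3$, $h_1\in H_1$, $h_2\in H_2$ and $h_1h_2\in H_\alpha$, then $h_1=h_2=1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S_1,S_2,\ldots$ list the square-zero matrices in $M_3(k)\otimes M_m(k)$ that commute with $X_{12}(1)$. They include $E_{12}\otimes b$, $E_{13}\otimes b$ and $E_{32}\otimes b$ for all $b$, and $1\otimes b$ when $b^2=0$. Their joint commutant is therefore $k1+k(E_{12}\otimes1)$, and their centralizer in $K$ is $\langle X_{12}(1)\rangle$. Set
$$w:=\prod_j(1+\zeta^{2^j}S_j)\in\SL_n(k[\zeta])\leq G.$$
If $\kappa$ and $w^{-1}\kappa w$ both lie in $K$, then setting $\zeta=0$ shows that they are equal. Thus $\kappa$ commutes with the coefficients of $w$, which include every $S_j$. Hence $K\cap wKw^{-1}=\langle X_{12}(1)\rangle$.

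Each $x\in\mathcal T$ has the form $gX_{12}(1)g^{-1}$ with $g\in G$. Indeed, conjugation by an elementary matrix removes the second factor of $xy^{\pm1}$, and then signed block permutations and the matrices $\diag(a,1,a^{-1})$ suffice. Assign to each entry $x$ its own two indices $\alpha,\beta$, and set $g_\alpha:=g$ and $g_\beta:=gw$. Applying the endomorphisms of $R$ that kill $P_\alpha$ and $P_\beta$ shows that $H_\alpha\cap H_\beta=g(K\cap wKw^{-1})g^{-1}$. This proves (1).

Let $\varepsilon:R\to k[\zeta^{\pm1}]$ kill all the $P_\alpha$. The set $\Omega:=\bigcup_{\alpha\geq3}\varepsilon(H_\alpha)$ is finite. Choose $g_1,g_2\in\SL_n(k[\zeta])$ such that
$$g_1\kappa_1g_1^{-1}g_2\kappa_2g_2^{-1}\notin\Omega\qquad\text{for all }(\kappa_1,\kappa_2)\in K^2\setminus\{(1,1)\}.$$
This is possible because nontrivial elements of $K$ are noncentral, so we are avoiding finitely many proper subvarieties of the irreducible variety $\SL_n\times\SL_n$, in which $\SL_n(k[\zeta])^2$ is Zariski dense. If $h_1h_2=h_\alpha\in H_\alpha$, then applying $\varepsilon$ shows that all three elements have trivial $K$-component. Killing $P_2$ and $P_\alpha$ then gives $h_1=1$, and similarly $h_2=1$.
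\end{proof}

Let $I$ be the disjoint union of the $G/H_\alpha$. Points of $G/H_\alpha$ are \emph{vertices of color $\alpha$}, and $o_\alpha$ denotes the vertex $H_\alpha$.

\begin{lemma}\label{stabilizer}
The common stabilizer of two distinct vertices has the Haagerup property.
\end{lemma}

\begin{proof}
By Kurosh's theorem, a subgroup of $(\Gamma*F^0)\times K$ is virtually a free product of a free group and subgroups of conjugates of $\Gamma$. Applying this in each of the two vertex stabilizers, it suffices to prove the following. Let $\Gamma^{(\alpha)}$ be the scalar copy of $\Gamma$ in $P_\alpha$ and let $g\in G$. If $S:=\Gamma^{(\alpha)}\cap g\Gamma^{(\beta)}g^{-1}$ lacks the Haagerup property, then $\alpha=\beta$ and $g\in\Gamma^{(\alpha)}\times K$.

For $\gamma\in S$, write $\gamma g=g\gamma'$. Let $\Sigma\subseteq P$ be the union of the supports of the entries of $g$. Then $S$ acts on this finite set by $x\mapsto\gamma x\gamma'^{-1}$. The kernel $S_0$ of this action lacks the Haagerup property, and it lies in $\Gamma^{(\alpha)}\cap x\Gamma^{(\beta)}x^{-1}$ for each $x\in\Sigma$. The edge stabilizers in the Bass--Serre tree of $P$ are cyclic, so $\alpha=\beta$ and $\Sigma\subseteq\Gamma^{(\alpha)}$.

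The group $S_0$ centralizes $x'x^{-1}$ for all $x,x'\in\Sigma$. But the centralizer of a nontrivial element of $\SL_3(\Z)$ is solvable or virtually embeds in $\GL_2(\Z)$, and so has the Haagerup property. Hence $\Sigma=\{x\}$ and $x^{-1}g\in\GL_n(k)\cap G$. The augmentation $R\to k$ shows that this last group is $K$.
\end{proof}

\subsection{The crossed product}
Make $I$ into a graph whose edges are the $G$-translates of
$$\{o_1,o_2\},\qquad\{o_1,o_\alpha\},\qquad\{o_2,o_\alpha\}\qquad(3\leq\alpha<\ell).$$
By Lemma \ref{choice}(2), edges have trivial stabilizers. Vertices of the same color are never adjacent.

Fix $0<\lambda<1/9$. For $\alpha<\ell$, let $A_\alpha:=\C^2$, with a minimal projection $p_\alpha$ of trace $\lambda^\alpha$ and with the trivial action of $H_\alpha$. Let $z_\alpha$ be $p_\alpha-\lambda^\alpha$ normalized in $\|\cdot\|_2$; it is self-adjoint and invertible. Fix a homomorphism $\omega:H_\ell\to\SU(3)$ that kills $\Gamma_\ell$ and $K$ and maps the free group $F_\ell^0$ onto a dense subgroup. Let $H_\ell$ act on $A_\ell:=M_3(\C)$ by $\operatorname{Ad}\omega$.

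Inducing these actions gives a $G$-equivariant family of algebras $(A_j)_{j\in I}$ with $A_{o_\alpha}=A_\alpha$. Let $\mathcal A_\lambda$ be their tracial graph product \cite{CF}, and set
$$M_\lambda:=\mathcal A_\lambda\rtimes G.$$
Recall that in a graph product the algebras at adjacent vertices commute. A product of trace-zero letters $a_r\in A_{j_r}$ is a \emph{reduced word} if any two letters at the same vertex are separated by a letter at a different, nonadjacent vertex. The space $L^2(\mathcal A_\lambda)$ is the orthogonal sum of the tensor products $\bigotimes_r(A_{j_r}\ominus\C)$ over reduced sequences of vertices, taken up to commutation. We write $z_j$ for the translate of $z_\alpha$ to a vertex $j$. The opposite algebra of $M_\lambda$ is isomorphic to its complex conjugate, so it is given by the same construction with $\bar\omega$ in place of $\omega$.

\section{Property (T) implies Localization}

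\emph{In this section, $M=M_\lambda$, and all representations are diffuse representations of a fixed group with property (T).}

Set $B_\beta:=L(H_\beta)$ and $C_\beta:=A_\beta\rtimes H_\beta$. It is convenient to put $H_0:=G$ and $A_0:=\C$, so that $B_0=C_0=N$. For $\beta\geq1$, a representation has \emph{type $\beta$} if it takes values in $(C_\beta)_\infty$. It has \emph{type $0$} if it takes values in $N_\infty$ and $\pi\not\prec_NB_\beta$ for all $\beta\geq1$.

\begin{lemma}\label{inter}
Let $x\in M_\infty$ be an intertwiner from a representation $\pi'$ of type $\gamma$ to a representation $\pi$ of type $\beta$. If $\beta\neq\gamma$, then $x=0$. If $\beta=\gamma$, then $x\in(C_\beta)_\infty$.
\end{lemma}

\begin{proof}
Taking adjoints, assume that $\beta=0$ if $\gamma=0$. To $au_g$, with $a$ a reduced word, associate the set consisting of the vertices of $a$ together with $o_\beta$ and $go_\gamma$; omit $o_\beta$ if $\beta=0$ and $go_\gamma$ if $\gamma=0$. This gives a decomposition $L^2(M_\infty)=\bigoplus_\Sigma\mathcal H_\Sigma$ over finite sets $\Sigma\subseteq I$, with
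$$A_\beta u_h\,\mathcal H_\Sigma\,C_\gamma\subseteq\mathcal H_{h\Sigma}\qquad(h\in H_\beta).$$
Call $\Sigma$ \emph{large} if $|\Sigma|\geq2$, or if $\beta=0$ and $\Sigma\neq\emptyset$. Let $S_\Sigma$ be its pointwise stabilizer in $H_\beta$. For large $\Sigma$ we have $\pi\not\prec_{C_\beta}A_\beta\rtimes S_\Sigma$. This holds by definition if $\beta=0$, and otherwise by Lemma \ref{stabilizer} and Fact \ref{kazhdan}(2).

By Fact \ref{popa}, there are $g_\nu$ such that the part of the Fourier series of $\pi(g_\nu)$ on any coset of any such $S_\Sigma$ tends to $0$. For any $\Sigma'$, the set $\{h\in H_\beta:h\Sigma=\Sigma'\}$ is a finite union of these cosets. It follows that $\pi(g_\nu)\xi\pi'(g_\nu)^*\to0$ weakly when $\Sigma$ is large and $\xi\in\mathcal H_\Sigma$ is bounded. By density, this holds for every $\xi$ in the sum of the large $\mathcal H_\Sigma$. The component of $x$ in that sum is invariant, so it vanishes.

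If $\beta=0$, only $\Sigma=\emptyset$ remains, which forces $\gamma=0$ and $x\in N_\infty$. Otherwise only $\Sigma=\{o_\beta\}$ remains, which forces $\gamma=\beta$ and $x\in(C_\beta)_\infty$.
\end{proof}

Applying the lemma to $\Gamma_1$ and $\Gamma_2$ gives $N'\cap M\subseteq C_1\cap C_2=\C$. Thus $M$ and $N$ are separable II$_1$ factors. They contain $L(\SL_3(\Z))$ and so are nonamenable.

\begin{lemma}\label{decomp}
Every representation in $M_\infty$ is equivalent to a direct sum $\pi_0\oplus\cdots\oplus\pi_\ell$ with $\pi_\beta$ of type $\beta$. For a representation in $N_\infty$, the equivalence can be chosen in $N_\infty$, with $\pi_\beta$ taking values in $(B_\beta)_\infty$.
\end{lemma}

\begin{proof}
By exhaustion, it suffices to find in each nonzero $\pi$ a nonzero summand of the required form. First let $\pi$ take values in $N_\infty$. If it does not have type $0$, then a nonzero partial isometry $v\in N_\infty$ intertwines a representation in some $(B_\beta)_\infty$, $\beta\geq1$, with $\pi$. We may assume this representation is diffuse, since $v$ vanishes on its atomic part. By Lemma \ref{inter}, $v^*v\in(C_\beta\cap N)_\infty=(B_\beta)_\infty$, so $v^*\pi v$ is the desired summand.

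For the general case, let $Q_\alpha$ be generated by $N$ and $A_1,\ldots,A_\alpha$, so that $Q_0=N$ and $Q_\ell=M$. Let $D_\alpha$ be generated by $B_\alpha$ and the $A_j$ with $j$ adjacent to $o_\alpha$ and of color less than $\alpha$. Then
$$Q_\alpha=Q_{\alpha-1}*_{D_\alpha}(D_\alpha\vee A_\alpha).$$
To see this, expand a product $x_0a_1x_1\cdots a_rx_r$, where $r\geq1$, the $a_j\in A_\alpha$ have trace zero, the $x_j$ lie in $Q_{\alpha-1}$, and $x_1,\ldots,x_{r-1}$ are orthogonal to $D_\alpha$. Two consecutive letters of color $\alpha$ either sit at distinct, nonadjacent vertices or are separated by a letter not adjacent to their common vertex. So none of these letters merge under reduction, and the product is orthogonal to $Q_{\alpha-1}$.

The algebra $D_\alpha\vee A_\alpha=A_\alpha D_\alpha$ is a finitely generated module over $D_\alpha\subseteq Q_{\alpha-1}$. So by Fact \ref{kazhdan}(1), every nonzero representation in $(Q_\alpha)_\infty$ has a nonzero invariant $Q_{\alpha-1}$-submodule of finite dimension. Descending from $\alpha=\ell$, we get $\pi\prec_MN$. By the first paragraph, a nonzero partial isometry $v$ intertwines a representation of some type $\beta$ with $\pi$. By Lemma \ref{inter}, $v^*v\in(C_\beta)_\infty$, so $v^*\pi v$ has type $\beta$.
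\end{proof}

\section{Stability implies Rigidity}

\begin{thm}\label{main}
Let $\lambda,\mu\in(0,1/9)$ and $t>0$.
\begin{enumerate}
\item If $\theta:M_\mu\to(M_\lambda^t)^\cU$ is an embedding, then $\mu=\lambda$, $t$ is an integer, and there is a representation $\sigma:G\to U(t)$ such that $\theta$ is unitarily conjugate to
$$au_g\mapsto au_g\otimes\sigma(g)\in M_\lambda\otimes M_t(\C)\qquad(a\in\mathcal A_\lambda,\ g\in G).$$
\item There is no embedding $M_\mu^{\mathrm{op}}\to(M_\lambda^t)^\cU$.
\end{enumerate}
\end{thm}

\emph{For the rest of this section, $M=M_\lambda$ and $\theta$ is an embedding of $M_\mu$ or $M_\mu^{\mathrm{op}}$ into $(M^t)^\cU$.} For $\alpha<\ell$, let $Z_\alpha$ be the image under $\theta$ of the element $z_\alpha$ of the domain. Since $\overline F_\alpha\cap H_\alpha=F_\alpha$ has infinite index in $\overline F_\alpha$,
\begin{equation}\label{weak}
0\text{ is a weak limit of elements }\theta(u_h)Z_\alpha\theta(u_h)^*\text{ with }h\in\overline F_\alpha.
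\end{equation}

For a subalgebra $B\subseteq M$, the boldface letter $\bB$ denotes the algebra of sequences in $B_\infty$ that are bounded in both $\|\cdot\|$ and $\|\cdot\|_2$, modulo those with $\lim_\cU\|x_i\|_2=0$. Conditional expectations are applied coordinatewise, and $a\in M$ multiplies $\bM$ as $a\otimes1$. The algebra $(M^t)^\cU$ is a corner of $\bM$. We freely conjugate $\theta$ by partial isometries in $\bM$ with initial projection $\theta(1)$. Note that, given two sequences of representations of a group with property (T), every intertwiner in $\bM$ between them is represented by a sequence of exact intertwiners.

Let $\pi_i$ be the representations of $\St_n(R)$ given by Theorem \ref{stable} for $g\mapsto\theta(u_g)$. We need them to induce representations of $\Gamma_\alpha$ and $\Gamma_\alpha'$. Consider the standard lifts $h_{jl}(r)\in\St_n(R)$ of the matrices $\diag(\ldots,r,\ldots,r^{-1},\ldots)$. They act on the Steinberg generators just as these matrices act on elementary matrices \cite[\S9]{Mi}. So, in the group they generate, the kernel of the map to $G$ is central in $\St_n(R)$. The image contains each $P_\alpha$, since $P_\alpha$ is perfect.

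Now $\SL_3(\Z)$ is perfect and has finite Schur multiplier \cite{vdK}. Taking commutator subgroups of preimages and conjugating, we find that each $\Gamma_\alpha$ and $\Gamma_\alpha'$ is the quotient of a subgroup of $\St_n(R)$ by a finite central subgroup of $\St_n(R)$. After removing summands whose trace tends to $0$, the $\pi_i$ kill these finite subgroups. They then induce representations of $\Gamma_\alpha$ and $\Gamma_\alpha'$, whose values at the common element $u$ differ by a unitary commuting with the whole image of $\pi_i$. We make this adjustment whenever we apply Theorem \ref{stable}.

\begin{lemma}\label{atomic}
For $\alpha<\ell$, the unit of the atomic part of $\pi_i|_{\Gamma_\alpha}$ has trace tending to $0$.
\end{lemma}

\begin{proof}
Let $d_i,d_i'$ be the units of the atomic parts for $\Gamma_\alpha,\Gamma_\alpha'$. Let $w$ and $w'=cw$ be the respective values at $u$, with $c$ central. By Fact \ref{bekka}, the diffuse part for $\Gamma_\alpha$ generates a copy of $L(\Gamma)$. This factor commutes with $c$, so the vectors $w'^j(\pi_i(1)-d_i)$, $j\in\Z$, are orthogonal. On the other hand, $d_i'w'^{j!}\to d_i'$ as $j\to\infty$. Hence $d_i'\leq d_i$, and by symmetry $d_i=d_i'$.

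Set $d:=(d_i)$. By property (T), $Z_\alpha$ has representatives commuting with $\pi_i(\Gamma_\alpha)$, so it commutes with $d$. Thus $Z_\alpha d$ lies in $d\bM d$ and commutes with $\theta(u_h)$ for $h\in F_\alpha$. Conjugation by $\Gamma_\alpha'$ on $L^2(d_iM_\infty d_i)$ is a congruence representation. By Fact \ref{expand}, $Z_\alpha d$ commutes with $\theta(u_h)$ for all $h\in\overline F_\alpha$. By \eqref{weak}, $Z_\alpha d=0$, so $d=0$.
\end{proof}

We may therefore discard atomic parts, both for $\St_n(R)$ and for these $\Gamma_\alpha$, without changing anything in $\bM$. Call $v\in\bM$ \emph{tame} if it is an intertwiner from a representation of $G$ in $\bN$ to $g\mapsto\theta(u_g)$.

\begin{lemma}\label{orth}
If $v,v'$ are tame and $\alpha<\ell$, then $E_N(v'^*Z_\alpha v)=0$.
\end{lemma}

\begin{proof}
Let $\rho,\rho'$ be the corresponding representations in $\bN$. The element $x:=E_N(v'^*Z_\alpha v)$ intertwines their restrictions to $F_\alpha$. View it as an off-diagonal element commuting with $(\rho\oplus\rho')(F_\alpha)$. Since $N$ is Connes embeddable, the algebra generated by $x$ and $(\rho\oplus\rho')(G)$ embeds into an ultraproduct of matrix algebras. Apply Theorem \ref{stable} there. The resulting finite-dimensional representations of $\Gamma'_\alpha$ are congruence representations, so by Fact \ref{expand}, $x$ intertwines the restrictions to $\overline F_\alpha$. Thus
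$$x=E_N\big(v'^*\theta(u_h)Z_\alpha\theta(u_h)^*v\big)\qquad(h\in\overline F_\alpha),$$
and \eqref{weak} gives $x=0$.
\end{proof}

\begin{lemma}\label{inN}
After conjugating $\theta$, we may assume that the $\pi_i$ take values in $N_\infty$.
\end{lemma}

\begin{proof}
By Lemma \ref{decomp}, we may assume that $\pi_i=\bigoplus_\beta\pi_{i,\beta}$ with $\pi_{i,\beta}$ of type $\beta$. Let $e_\beta\in\bC_\beta$ be given by the units of the $\pi_{i,\beta}$. Fix $\beta\geq1$; we show that $e_\beta=0$.

Let $a_1=1,a_2,\ldots,a_r$ be an orthonormal basis of $A_\beta$. The projection $e_0$ is tame. So is the row $(e_\beta a_1,\ldots,e_\beta a_r)$, for the representation
$$g\mapsto\big(E_{B_\beta}(a_j^*\theta(u_g)e_\beta a_l)\big)_{j,l}.$$
By Lemma \ref{orth}, $E_N(e_\gamma Z_1e_\beta a_j)=0$ for $\gamma\in\{0,\beta\}$ and all $j$.

Now restrict to $\Gamma_1$ and discard atomic parts. For $\gamma\geq1$, the restriction of $\pi_{i,\gamma}$ has type $\gamma$. The restriction of $\pi_{i,0}$ splits into types by an equivalence in $N_\infty$. Since $Z_1$ is a $\Gamma_1$-intertwiner, Lemma \ref{inter} shows that $e_\gamma Z_1e_\beta=0$ for $\gamma\notin\{0,\beta\}$, and that $e_\gamma Z_1e_\beta\in\sum_j\bN a_j^*$ for $\gamma\in\{0,\beta\}$. We have just seen that the coefficients in this sum vanish. So $Z_1e_\beta=0$, whence $e_\beta=0$.
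\end{proof}

\begin{lemma}\label{vertex}
We have $\mu=\lambda$. For each $\alpha<\ell$ there is a partial isometry $V_\alpha\in\bN$ with $V_\alpha V_\alpha^*=\theta(1)$, $V_\alpha^*V_\alpha\in\bB_\alpha$ and $Z_\alpha=V_\alpha z_\alpha V_\alpha^*$.
\end{lemma}

\begin{proof}
The projection $\theta(1)$ is now tame, so $E_N(\theta(p_\alpha))=\mu^\alpha\theta(1)$ by Lemma \ref{orth}. Apply Lemmas \ref{decomp} and \ref{inter} to $\pi_i|_{\Gamma_\alpha}$. We get partial isometries $v_0,\ldots,v_\ell\in\bN$ with $\sum v_\beta v_\beta^*=\theta(1)$ and $f_\beta:=v_\beta^*v_\beta\in\bB_\beta$, and projections $e_\beta\leq f_\beta$ in $\bC_\beta$, such that
$$\theta(p_\alpha)=\sum_\beta v_\beta e_\beta v_\beta^*,\qquad E_{B_\beta}(e_\beta)=\mu^\alpha f_\beta.$$
For $\beta=0$ this forces $f_0=0$. Since $C_\ell$ has an orthonormal basis of nine unitaries over $B_\ell$, we have $e_\ell\leq9E_{B_\ell}(e_\ell)=9\mu^\alpha f_\ell$. As $9\mu^\alpha<1$, it follows that $e_\ell=f_\ell=0$.

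For the remaining $\beta$, write $e_\beta=e'p_\beta+e''(1-p_\beta)$ with projections $e',e''\in\bB_\beta$. Then
$$\lambda^\beta e'+(1-\lambda^\beta)e''=\mu^\alpha f_\beta.$$
Since $1-\lambda^\beta>\mu^\alpha$, we get $e''=0$. If $f_\beta\neq0$, we then get $\lambda^\beta=\mu^\alpha$ and $e'=f_\beta$.

Taking $\alpha=1$ shows that $\mu=\lambda^j$ for an integer $j\geq1$, and taking $\alpha=\ell-1$ shows that $j=1$. So only $\beta=\alpha$ contributes, and we set $V_\alpha:=v_\alpha$.
\end{proof}

For an integer $t$, let $1_t$ denote the unit of $M_t(\C)\subseteq\mathcal B(\ell^2)$.

\begin{lemma}\label{edge}
The number $t$ is an integer. If $o_\alpha$ and $o_\beta$ are adjacent, then there is $\xi_{\alpha\beta}\in\bN$ with initial projection $1_t$ and final projection $\theta(1)$ such that
$$Z_\alpha\xi_{\alpha\beta}=\xi_{\alpha\beta}z_\alpha,\qquad Z_\beta\xi_{\alpha\beta}=\xi_{\alpha\beta}z_\beta.$$
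\end{lemma}

\begin{proof}
Set $V:=V_\alpha^*V_\beta$ and $Y:=Vz_\beta V^*$. Then $Y$ commutes with $z_\alpha$, and $\|V\|_2^2=\|Y\|_2^2=t$. Represent $V$ by contractions $\sum_gV_gu_g$, with Hilbert--Schmidt coefficients $V_g$. We suppress the sequence index and take limits along $\cU$. We have
$$Y=\sum_{g,g'}V_gV_{g'}^*\,z_{go_\beta}u_{gg'^{-1}}.$$
Let $Y'$ be the component of $Y$ along the vectors $z_ju_g$ with $j$ adjacent to $o_\alpha$ and $g\in H_\alpha$. For all the other $z_ju_g$ with $j$ of color $\beta$, the vectors $z_\alpha z_ju_gz_\alpha=z_\alpha z_jz_{go_\alpha}u_g$ are orthonormal and have reduced length three. Both $z_\alpha Y'z_\alpha$ and $z_\alpha^2Y$ involve only words of length at most two. Since $\|z_\alpha Yz_\alpha-z_\alpha^2Y\|_2\to0$, we conclude that $\|Y-Y'\|_2\to0$.

The vertices of color $\beta$ adjacent to $o_\alpha$ form the orbit $H_\alpha o_\beta$, and $H_\alpha\cap H_\beta=1$. Therefore
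$$Y'=\sum_{h,h'\in H_\alpha}\Big(\sum_{g\in H_\beta}V_{hg}V_{h'g}^*\Big)z_{ho_\beta}u_{hh'^{-1}},\qquad\|Y'\|_2^2=\sum_js_j^4,$$
where the $s_j\leq1$ are the singular values of the matrix $(V_{hg^{-1}})_{h\in H_\alpha,\,g\in H_\beta}$. This matrix is the compression of $V$ to an operator from $L^2(B_\beta)\otimes\ell^2$ to $L^2(B_\alpha)\otimes\ell^2$. Now $\sum s_j^4\to t$, while $\sum s_j^2\leq\|V\|_2^2\to t$. Hence $\sum s_j^2(1-s_j^2)\to0$. So $t$ is an integer, and the $t$ largest singular values tend to $1$.

Let $y$ and $x$ be the $\infty\times t$ matrices over $L^2(B_\beta)$ and $L^2(B_\alpha)$ whose columns are the corresponding right and left singular vectors. Then $\|Vy-x\|_2\to0$. Also $y^*y-y^*V^*Vy$ is positive with trace tending to $0$, so $\|x^*x-y^*y\|_1\to0$. The expectation $E_{B_\alpha}$ is the trace on $B_\beta$, so $E_{B_\alpha}(y^*y)=1_t$. Thus both $x^*x$ and $y^*y$ tend to $1_t$ in $L^1$. As $(s-1)^2\leq|s^2-1|$ for $s\geq0$, we may replace $x$ and $y$ by their polar parts.

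This gives $x\in\bB_\alpha$ and $y\in\bB_\beta$ with $x^*x=y^*y=1_t$ and $Vy=x$. Set $\xi_{\alpha\beta}:=V_\alpha x=V_\beta y$. Its initial projection is $1_t$, and its final projection is $\theta(1)$ by equality of traces. The two identities hold because $z_\alpha$ commutes with $\bB_\alpha$ and $z_\beta$ with $\bB_\beta$.
\end{proof}

\begin{lemma}\label{triangle}
After conjugating $\theta$ by $\xi_{12}^*$, we have $Z_\alpha=z_\alpha\otimes1_t$ for all $\alpha<\ell$, and $\theta(u_x)\in L(\langle x\rangle)\otimes M_t(\C)$ for all $x\in\mathcal T$.
\end{lemma}

\begin{proof}
The first assertion holds for $\alpha=1,2$ by construction. For $b\in N_\infty$, a Fourier expansion gives $\|z_\alpha b-bz_\alpha\|_2^2=2\|b-E_{B_\alpha}(b)\|_2^2$. So the commutant of $z_\alpha$ in $\bN$ is $\bB_\alpha$. For $3\leq\alpha<\ell$ it follows that
$$\xi_{1\alpha}\in\bB_1,\qquad\xi_{2\alpha}\in\bB_2,\qquad\xi_{1\alpha}^*\xi_{2\alpha}\in\bB_\alpha.$$
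By Lemma \ref{choice}(2),
$$\xi_{1\alpha}^*\xi_{2\alpha}=E_{B_\alpha}(\xi_{1\alpha}^*\xi_{2\alpha})=E_\C(\xi_{1\alpha})^*E_\C(\xi_{2\alpha}).$$
The left side is unitary, so the contraction $E_\C(\xi_{1\alpha})\in M_t(\C)$ is unitary and must equal $\xi_{1\alpha}$. Hence $Z_\alpha=z_\alpha\otimes1_t$.

For $h\in H_\alpha$, the element $\theta(u_h)\in\bN$ commutes with $Z_\alpha$ and so lies in $\bB_\alpha$. Since $E_{B_\alpha}E_{B_\beta}=E_{L(H_\alpha\cap H_\beta)}$, Lemma \ref{choice}(1) gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For neighbors $x,y\in\mathcal T_0$, write
$$\theta(u_x)=\sum_{c\in k}u_x^c\otimes a_c,\qquad\theta(u_y)=\sum_{c\in k}u_y^c\otimes b_c.$$
Applying Lemma \ref{triangle} to $xy=yx$ and to $xy^{-1}$ gives $a_cb_{c'}=b_{c'}a_c=a_cb_{c'}^*=0$ for $c\neq c'$. By unitarity, each of the families $(a_c^*a_c)$, $(a_ca_c^*)$, $(b_c^*b_c)$ and $(b_cb_c^*)$ sums to $1_t$. If two families $(S_c)$ and $(S'_c)$ of positive matrices sum to $1_t$, and $S_cS'_{c'}=0$ for $c\neq c'$, then $S_c=S_cS_c'=S_c'$. So all four families equal a single family of projections $(f_c)$.

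As the neighbor graph is connected, $(f_c)$ does not depend on $x$. Thus $f_c$ commutes with $\theta(N)$, and $\theta(u_x)f_c=u_x^c\otimes a_c$. The relation $[X_{12}(1),X_{23}(1)]=X_{13}(1)$ shows that $c^2=c$ whenever $f_c\neq0$. Moreover $f_0=0$, since $\theta(N)f_0$ is finite-dimensional. Hence $\theta(u_g)=u_g\otimes\sigma(g)$ for a representation $\sigma:G\to U(t)$.

It remains to determine $\theta$ on $A_\ell$. By Fact \ref{bekka}, $\sigma$ has finite image on $\Gamma_\ell$ and on $\Gamma_\ell'$. Set $\Lambda:=\Gamma_\ell\cap\ker\sigma$. By Lemma \ref{inter}, the commutant of $\Lambda$ in $M$ lies in $C_\ell$. Nontrivial elements of $\Gamma_\ell*F_\ell^0$ have infinite $\Lambda$-conjugacy classes, so this commutant is the finite-dimensional algebra $A_\ell\otimes L(K)$. By property (T),
$$\theta(A_\ell)\subseteq A_\ell\otimes L(K)\otimes M_t(\C).$$
For $h\in F_\ell^0\cap\ker\sigma$, the unitary $\theta(u_h)$ acts on this algebra as $\operatorname{Ad}(\omega(h)\otimes1)$. These $\omega(h)$ are dense in $\SU(3)$, because $\SU(3)$ is connected.

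For $g\in\SU(3)$, write $g^\sharp=g$ if the domain of $\theta$ is $M_\mu$, and $g^\sharp=\bar g$ if it is $M_\mu^{\mathrm{op}}$. By equivariance and density, $U(g):=\theta(g^\sharp)^*(g\otimes1)$ commutes with $\theta(A_\ell)$. So $U$ is a continuous representation of $\SU(3)$, and normalized traces satisfy
$$\tr(g)=\tr(g^\sharp)\tr(U(g)).$$
Thus $|\tr(U(g))|=1$ on the dense set where $\tr(g)\neq0$. It follows that $U$ is scalar, and hence trivial, as $\SU(3)$ is perfect. For $g^\sharp=\bar g$ this is impossible, since $\tr(g)$ is not always real. This proves (2). For $g^\sharp=g$ it says that $\theta(a)=a\otimes1_t$ on $A_\ell$. Together with Lemma \ref{triangle}, this proves (1).
\end{proof}

\section{Consequences for Ultrapowers and Universal Theories}

\emph{In this section, $M$ is any one of the factors $M_\lambda$.} We first record the answers to the two questions from the introduction.

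\begin{cor}
The factor $M$ is nonamenable, and every embedding $M\to M^\cU$ is unitarily conjugate to the diagonal embedding. The factor $M_2(M)$ does not embed into $M^\cU$.
\end{cor}

\begin{proof}
When $t=1$, the representation $\sigma$ in Theorem \ref{main} is trivial because $G$ is perfect. An embedding $M_2(M)\to M^\cU$ would restrict on a corner to an embedding $M\to(M^{1/2})^\cU$.
\end{proof}

The next corollary is the version for factors of the proposition of Goldbring and Hart on type II$_1$ algebras \cite[Section 4]{GH}.

\begin{cor}\label{order}
We have $\Th_\forall(M_\mu^s)\leq\Th_\forall(M_\lambda^t)$ if and only if $\mu=\lambda$ and $t/s$ is an integer. In particular, there are continuum many pairwise incomparable universal theories of II$_1$ factors. Moreover, the values of a single universal sentence on the factors $M^t$ fill a nondegenerate interval.
\end{cor}

\begin{proof}
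By Fact \ref{logic} and amplification, the inequality holds exactly when $M_\mu$ embeds into $(M_\lambda^{t/s})^\cU$, so Theorem \ref{main} applies. Choose a universal sentence $\varphi$ with different values on $M$ and $M^2$. If $t_i\to t>0$, then $\prod_\cU M^{t_i}\cong(M^t)^\cU$. Hence $t\mapsto\varphi^{M^t}$ is continuous, and it is nonconstant.
\end{proof}

Finally, a universal theory can force structural properties on all factors that share it.

\begin{cor}
Let $Q$ be a separable II$_1$ factor with $\Th_\forall(Q)=\Th_\forall(M)$. Then $Q$ does not have property Gamma, has trivial fundamental group, and is not isomorphic to $Q^{\mathrm{op}}$.
\end{cor}

\begin{proof}
Embed $M$ into $Q^\cU$. If $Q$ had property Gamma, a diagonal argument would give a projection $p\in M'\cap Q^\cU$ of trace $\frac12$. By Fact \ref{logic}, the algebra generated by $M$ and $p$ embeds into $M^\cU$. Cutting by $p$ would embed $M$ into $(M^{1/2})^\cU$, which is impossible.

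By Fact \ref{logic}, equality of universal theories passes to amplifications and to opposites. The other two assertions therefore follow from Corollary \ref{order} and Theorem \ref{main}(2).
\end{proof}

\end{document}
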